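\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Theorem~\ref{Main}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\down}{{\downarrow}}

\begin{document}

\title{Compressed words in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the compressed word problem, in deterministic polynomial time, for the mapping class group of any fixed orientable surface of finite type, and so for every braid group. We also find the Nielsen--Thurston type of a compressed mapping class in polynomial time. The proofs treat train track splitting sequences as words in a partially commutative monoid, and show that these words are as compressible as the mapping classes they represent.
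\end{abstract}

\maketitle

\section{Introduction}

A straight line program of size $n$ can describe a product of exponentially many Dehn twists. Such a product may send a short curve to one of doubly exponential length, whose coordinates have exponentially many digits. So the usual solutions to the word problem take exponential time on this input. Yet the mapping class is determined by only $O(n\log n)$ bits, and one expects its geometry to be very repetitive. We show that the repetition is visible in train track splitting sequences, and that it can be found efficiently.

The \emph{compressed word problem} for a finitely generated group asks whether the word produced by a given straight line program represents the identity. Lohrey~\cite{Loh06} solved it in polynomial time for free groups. Schleimer~\cite{Sch08} used this to solve the ordinary word problem in $\Aut(F_m)$, and extended the method to surface groups. Polynomial-time solutions are now known for nilpotent and virtually special groups~\cite{Loh14}, for hyperbolic groups~\cite{HLS}, and for groups hyperbolic relative to free abelian subgroups~\cite{HR}.

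For mapping class groups the ordinary word problem takes quasi-linear time~\cite{BS}, and on punctured surfaces one may allow powers of Dehn twists with binary exponents~\cite{Dyn}. Braid groups are linear~\cite{Big,Kra}, so their compressed word problem has a \emph{randomized} polynomial-time solution~\cite{Loh14}. Matrices are unlikely to give more at present: the compressed word problem for $\mathrm{SL}_3(\mathbb{Z})$ is equivalent to polynomial identity testing~\cite[Theorem~4.16]{Loh14}. For general mapping class groups we know of no earlier bound better than exponential time. We prove:

\begin{main}
For every orientable surface $S$ of finite type, the compressed word problem for $\MCG(S)$ can be solved in deterministic polynomial time.
\end{main}

Section~\ref{Sec:SLP} collects what we need about compressed words and \emph{traces}. Section~\ref{Sec:Tracks} encodes splitting sequences as traces and states two geometric results. The first, Theorem~\ref{Structure}, says that reordering a splitting sequence reaches, up to bounded error, every point between its ends. The second, Theorem~\ref{Compress}, says that if a mapping class has a small program then so does its splitting sequence. Section~\ref{Sec:Alg} gives the algorithm. Section~\ref{Sec:Apps} treats braid groups, group extensions, and the Nielsen--Thurston classification. The two geometric results are proved in Sections~\ref{Sec:Zippers} and~\ref{Sec:Compress}.

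Several ideas are borrowed. The cubical structure of commuting splits is due to Hamenst\"adt~\cite{Ham09}, and statements on density and fellow travelling of splitting sequences appear in her preprint~\cite{HamII}. Theorem~\ref{Structure} relies on the work of Masur, Mosher, and Schleimer~\cite{MMS}, and is close in spirit to the cubulation of hulls in~\cite{BHS}. Compressed traces were used for right-angled Artin groups by Lohrey and Schleimer~\cite{LS}. The counting in Section~\ref{Sec:Compress} is a geometric relative of the string attractor arguments of Kempa and Prezza~\cite{KP}.

\section{Straight line programs and traces}
\label{Sec:SLP}

We use the terminology of~\cite{Sch08}. A \emph{program} is a straight line program in Chomsky normal form, and its \emph{size} is the number of non-terminals. A \emph{composition system} may also use truncated non-terminals $A[i:j]$. Lengths, letter counts, reversals, and homomorphic images of compressed words can be computed in polynomial time. In polynomial time one can also convert a composition system into a program~\cite{Hag}, test two compressed words for equality~\cite{Pla}, and search for one compressed word inside another~\cite{KRS}.

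A \emph{transducer} is a finite automaton, possibly nondeterministic, which reads one letter and writes a word at each move.

\begin{lemma}
\label{Transduce}
Fix a transducer. Given a program for $w$, we can decide in polynomial time whether $w$ is accepted and, if so, find a program for the output of some accepting run.
\end{lemma}

\begin{proof}
Working upwards, decide for each non-terminal $A$ and states $p,q$ whether some run from $p$ to $q$ reads the word produced by $A$. If one does, and $A\to A'A''$, choose a suitable middle state $r$ and add the production $(A,p,q)\to(A',p,r)(A'',r,q)$.
\end{proof}

\begin{lemma}
\label{Recompress}
Given a program for $w$, we can find in polynomial time a program for $w$ whose size is bounded by a fixed polynomial in the size of the smallest one.
\end{lemma}

\begin{proof}
Write $w=u_1\cdots u_k$, where $u_i$ is the longest non-empty prefix of the remaining word that occurs in $u_1\cdots u_{i-1}$, or a single letter if there is none. Rytter~\cite{Ryt} shows that $k$ is at most the size of any program for $w$. Each $u_i$ is found by binary search and pattern matching. The factorization is a composition system of size $O(k)$, which we convert into a program.
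\end{proof}

Fix an integer $c$ and call $1,\dots,c$ \emph{labels}. A letter of the alphabet $\Sigma$ is an unordered pair of distinct labels together with a direction, left or right. Two letters \emph{commute} if they share no label. A \emph{trace} is a word in $\Sigma^*$ up to exchanging adjacent commuting letters.

The \emph{heap} $P$ of a word $w$ is its set of positions, with the partial order generated by the relation ``is earlier than, and shares a label with.'' It depends only on the trace. The positions with a given label form a chain, and these $c$ chains cover $P$. An \emph{ideal} is a downward closed subset of $P$. Ideals correspond to prefixes of the trace, and we specify an ideal by its letter counts. Write $\down e$ for the smallest ideal containing $e$. An ideal meets each chain in an initial segment, and so:
\begin{equation}
\label{Width}
\parbox{0.85\textwidth}{The union, or intersection, of a non-empty family of ideals equals that of at most $c$ members of the family.}
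\end{equation}

A set $Q=J\setminus I$, where $I\subset J$ are ideals, is \emph{convex}. It spells a word $w_Q$, whose trace we call the trace of $Q$. A convex set meets the occurrences of each letter in an interval, and so:
\begin{equation}
\label{Cut}
\parbox{0.85\textwidth}{The word $w_Q$ is obtained by cutting $w$ into at most $2|\Sigma|+1$ segments and erasing from each segment all letters outside some subalphabet.}
\end{equation}

\begin{example}
If $a$ and $b$ commute then every shuffle of $a^N$ with $b^N$ has the same trace. One of these words has a program of size $O(\log N)$, but most have no small program. Thus we need a normal form before applying Lemma~\ref{Recompress}.
\end{example}

\begin{lemma}
\label{Traces}
Given programs for $u,w\in\Sigma^*$, we can in polynomial time:
\begin{enumerate}
\item[(a)] compute $\down e$ for a given position $e$ of $w$, and a program for $w_Q$ for a given convex set $Q$;
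\item[(b)] decide whether the trace of $u$ is a prefix of the trace of $w$;
\item[(c)] compute a program for a word $\nf(w)$ which represents, and depends only on, the trace of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
To find $\down e$, scan leftwards from $e$ with a transducer, keeping each letter that shares a label with one already kept. The rest of (a) follows from~\eqref{Cut}.

For (b), check for each label $i$ that the subsequence of $u$ with label $i$ is a prefix of the corresponding subsequence of $w$. This is clearly necessary. It implies that the first letter of $u$ can be commuted to the front of $w$, so by induction it is sufficient.

For (c), assign to each position $e$ the vector of sizes of the intersections of $\down e$ with the $c$ chains. Sort the positions lexicographically by these vectors. This is a linear extension of $P$; let $\nf(w)$ be the word it spells. Initial segments of a chain can be compared by inclusion, so the new order is definable in monadic second-order logic over $w$. By a theorem of Engelfriet and Hoogeboom~\cite{EH}, a function so defined is computed by a deterministic two-way transducer. To apply this machine to a program, record for each non-terminal, side of entry, and state of entry: the side and state of exit, and a non-terminal for the output. A terminating visit to $A\to A'A''$ consists of boundedly many visits to $A'$ and $A''$, so these data can be computed upwards.
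\end{proof}

\section{Train tracks}
\label{Sec:Tracks}

Except where we say otherwise, $S$ is connected and oriented, has no boundary, and has at least two curves in a pants decomposition. Punctures are allowed. Curves are simple, essential, and non-peripheral. Fix a finite generating set for $G=\MCG(S)$.

Implied constants depend only on these choices and on the constants in the hypotheses at hand. We write $a\lesssim b$ for $a\le b+O(1)$ and $a\approx b$ for $|a-b|=O(1)$. A quantity is \emph{large} if it exceeds a suitable constant of this kind.

A \emph{track} is an isotopy class of complete train track with its switches labelled $1,\dots,c$. Here \emph{complete} means trivalent and birecurrent, with every complementary region a trigon or a once-punctured monogon~\cite{PH}. The group $G$ acts on the set $\T$ of tracks with finitely many orbits. The action is free, since an orientation-preserving symmetry that fixes each switch also fixes each half-branch. Give $\T$ a proper $G$-invariant metric $d$ quasi-isometric to the word metric, and fix a basepoint $o\in\T$.

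Choose equivariantly, for each track, a finite-area hyperbolic metric on $S$. In this metric, train paths lift to uniform quasi-geodesics, and a bi-infinite lifted train path is determined by its endpoints (see~\cite[Section~1.5]{PH} and~\cite[Proposition~3.3.3]{Mos}). A multicurve is \emph{short} at a track if it has length $O(1)$ there. Equivalently, it can be drawn to cross the track $O(1)$ times.

Suppose the switches $i$ and $j$ of $\tau$ are joined by a large branch, and $a\in\Sigma$ has labels $i$ and $j$. Let $\tau\cdot a$ be the result of splitting this branch in the direction of $a$, provided that it is complete. Labels travel with the cusps. Otherwise $\tau\cdot a$ is undefined. If $\tau'=\tau\cdot w$ for a word $w$ then $\tau$ \emph{splits to} $\tau'$.

Commuting letters have disjoint supports. Also, transverse recurrence passes forwards along a split and recurrence passes backwards. So $\tau\cdot w$, and whether it is defined, depends only on the trace of $w$. The converse also holds; compare~\cite[Section~5]{Ham09}.

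\begin{lemma}
\label{Unique}
If $\tau\cdot u=\tau\cdot v$ then $u$ and $v$ have the same trace.
\end{lemma}

\begin{proof}
Push the bi-infinite train paths of $\sigma=\tau\cdot u$ down to $\tau$. The resulting paths are determined by their endpoints, so they depend only on $\sigma$. Let $b$ be a large branch of $\tau$. If $u$ never splits $b$, then these paths cross $b$ along both diagonals. Otherwise the first letter of $u$ involving an end of $b$ splits $b$, and commutes to the front. Then the paths use exactly the diagonal selected by that letter. Thus $\sigma$ determines whether and how $b$ is split. So the first letter of either word can be commuted to the front of the other, and we induct.
\end{proof}

\subsection*{Subsurfaces}

A \emph{domain} is an isotopy class of connected essential subsurface, other than a pair of pants. We allow $S$ itself and annuli about curves. Write $Z\sqsubset Y$ for proper nesting; for an annulus $Z$ this requires the core to be non-peripheral in $Y$. Write $Z\perp Y$ if the domains are distinct and disjoint. Distinct domains that are neither nested nor disjoint \emph{overlap}. Thus for any $Y$ and $Z$, either $Z\sqsubseteq Y$, or $Z\perp Y$, or $\partial Y$ cuts $Z$.

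Let $\CC(Y)$ be the curve graph of $Y$. For $x\in\T$ choose, equivariantly, a vertex $\pi_Y(x)$ in the subsurface projection of the vertex cycles of $x$. Let $d_Y$ denote distance between projections. Say that $y$ is \emph{$K$-between} $x$ and $z$ if
\[
d_Y(x,y)+d_Y(y,z)\le d_Y(x,z)+K\quad\text{for all }Y.
\]
A path $x_0,\dots,x_N$ in $\T$ is \emph{$K$-monotone} if its steps have length at most $K$ and $x_j$ is $K$-between $x_i$ and $x_k$ whenever $i\le j\le k$. We omit $K$ when it is $O(1)$. Here are the known results that we use.

\begin{enumerate}
\item[(B1)] The graphs $\CC(Y)$ are hyperbolic and the maps $\pi_Y$ are coarsely Lipschitz, uniformly in $Y$. The stable translation lengths on $\CC(Y)$ of pseudo-Anosov maps of $Y$ have a positive lower bound~\cite{MM1,MM2}.
\item[(B2)] For large $\theta$, the distance $d(x,y)$ agrees, up to additive and multiplicative constants, with the sum of those $d_Y(x,y)$ that exceed $\theta$~\cite{MM2}.
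\item[(B3)] If $Z\sqsubset Y$ and $d_Z(x,y)$ is large, then every geodesic from $\pi_Y(x)$ to $\pi_Y(y)$ has a vertex that does not cut $Z$. Such a vertex is within $O(1)$ of $\pi_Y(\partial Z)$~\cite{MM2}.
\item[(B4)] If $Y$ and $Z$ overlap then $\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}=O(1)$ for all $x$~\cite{Beh}.
\item[(B5)] Any three tracks have a \emph{median}: a track between each two of them~\cite{BM}.
\item[(B6)] A multicurve $\alpha$ is short at $x$ if and only if $d_Z(x,\alpha)=O(1)$ for all $Z$ cut by $\alpha$. This is a standard consequence of (B2).
\item[(B7)] Splitting sequences are monotone, and are uniform quasi-geodesics in $\T$~\cite[Theorem~5.5 and Section~6]{MMS}.
\item[(B8)] Suppose $\tau$ splits to $\tau'$, $Y\ne S$, and $d_Y(\tau,\tau')$ is large. Then $\tau$ carries the core of $Y$ if $Y$ is an annulus, and carries a curve of $\CC(Y)$ otherwise~\cite[Theorem~5.3]{MMS}.
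\end{enumerate}

\begin{lemma}
\label{Short}
If $y$ is between $x$ and $z$, and $d_Y(x,y)$ and $d_Y(y,z)$ are large, then $\partial Y$ is short at $y$.
\end{lemma}

\begin{proof}
We verify (B6). If $Y\sqsubset Z$ then, by (B3), the geodesics in $\CC(Z)$ from $y$ to $x$ and to $z$ both pass near $\partial Y$. As $y$ is between, $d_Z(y,\partial Y)=O(1)$. Suppose instead that $Z$ overlaps $Y$ and $d_Z(y,\partial Y)$ is large. By (B4), $y$ is near $\partial Z$ in $\CC(Y)$, so $x$ and $z$ are not. By (B4) again, $x$ and $z$ are near $\partial Y$ in $\CC(Z)$. Hence so is $y$.
\end{proof}

\begin{lemma}
\label{Cross}
Let $x$ and $y$ be between $\tau$ and $\tau'$. If $d_Y(\tau,x)-d_Y(\tau,y)$ and $d_Z(\tau,y)-d_Z(\tau,x)$ are both large then $Y\perp Z$.
\end{lemma}

\begin{proof}
The geodesics $[\tau,y]$ and $[x,\tau']$ are far apart in $\CC(Y)$, while $[\tau,x]$ and $[y,\tau']$ are far apart in $\CC(Z)$. Clearly $Y\ne Z$. If $Z\sqsubset Y$ then (B3) forces the first two geodesics to pass near $\partial Z$, a contradiction. The case $Y\sqsubset Z$ is symmetric. If the domains overlap then one of the first two geodesics is far from $\partial Z$, and one of the last two is far from $\partial Y$. These have a common endpoint in $\T$, which violates (B4).
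\end{proof}

\subsection*{Reordering a splitting sequence}

Suppose $\tau'=\tau\cdot w$, and let $P$ be the heap of $w$. Each ideal $I$ gives a track $\tau_I=\tau\cdot w_I$. Put
\[
f_Y(I)=d_Y(\tau,\tau_I),\qquad L_Y=d_Y(\tau,\tau').
\]
By (B7), if $I\subset J$ then $d_Y(\tau_I,\tau_J)\approx f_Y(J)-f_Y(I)$. By (B1) and (B2):
\begin{equation}
\label{Coord}
\parbox{0.85\textwidth}{If $x$ and $y$ are between $\tau$ and $\tau'$, and $d_Y(\tau,x)\approx d_Y(\tau,y)$ for all $Y$, then $d(x,y)=O(1)$.}
\end{equation}
The following is proved in Section~\ref{Sec:Zippers}.

\begin{theorem}
\label{Structure}
Suppose that $\tau$ splits to $\tau'$.
\begin{enumerate}
\item[(a)] For all domains $Y$ and ideals $I,J$ we have
\[
f_Y(I\cup J)\approx\max\{f_Y(I),f_Y(J)\},\quad f_Y(I\cap J)\approx\min\{f_Y(I),f_Y(J)\}.
\]
\item[(b)] If $Y\perp Z$ then some ideal $I$ has $f_Y(I)\approx L_Y$ and $f_Z(I)\approx0$.
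\item[(c)] Every track between $\tau$ and $\tau'$ is within $O(1)$ of some $\tau_I$.
\end{enumerate}
\end{theorem}

By~\eqref{Width}, part (a) holds with a uniform error for arbitrary unions and intersections.

\begin{corollary}
\label{Compare}
If $f_Y(I)\lesssim f_Y(J)$ for all $Y$ then $|I\setminus J|=O(1)$.
\end{corollary}

\begin{proof}
By (a) and~\eqref{Coord} we have $d(\tau_J,\tau_{I\cup J})=O(1)$. Now use (B7).
\end{proof}

\begin{corollary}
\label{Fellow}
Suppose $\tau$ splits to $\tau'$, and $x_0,\dots,x_N$ is a monotone path from $\tau$ to $\tau'$. Then there are ideals $\emptyset=I_0\subset\dots\subset I_N=P$ with $d(x_j,\tau_{I_j})$ and $|I_{j+1}\setminus I_j|$ bounded.
\end{corollary}

\begin{proof}
Use (c) to choose $J_j$ with $\tau_{J_j}$ near $x_j$, taking $J_0=\emptyset$ and $J_N=P$. Put $I_j=J_0\cup\dots\cup J_j$. By (a) and monotonicity, $f_Y(I_j)\approx d_Y(\tau,x_j)$. Apply~\eqref{Coord} and (B7).
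\end{proof}

The next statement appears in~\cite{HamII}. We include a short proof.

\begin{corollary}
\label{Dense}
There is a constant $R$ so that, for all $x,y\in\T$, some track within $R$ of $x$ splits to some track within $R$ of $y$.
\end{corollary}

\begin{proof}
Fix a pseudo-Anosov map $\varphi$ whose laminations have only trigons and once-punctured monogons as complementary regions~\cite{MS}. Its orbit in $\CC(S)$ is a quasi-geodesic, so (B3) bounds $d_Y(o,\varphi^No)$ for all $N$ and all $Y\neq S$. Translating, assume that $y$ is near $o$. Replacing $\varphi$ by its inverse if necessary, $y$ is then between $x$ and $\varphi^No$ for all $N\ge0$.

There are finitely many tracks that together carry all measured laminations~\cite{PH}. Translating these, we find a track $\tau$ near $x$ carrying the attracting lamination of $\varphi$. All weights are positive, as the lamination is maximal. By~\cite[Corollary~3.4 and Theorem~3.5]{Ago}, the maximal splitting sequences of any two such tracks merge, and eventually become periodic under $\varphi$. So $\tau$ splits to a track $\tau'$ within $O(1)$ of $\varphi^No$, for some $N\geq0$. Apply Theorem~\ref{Structure}(c) to $y$.
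\end{proof}

Fix this $R$. Our second geometric result is proved in Section~\ref{Sec:Compress}. It asserts only that a small program exists.

\begin{theorem}
\label{Compress}
Suppose that $g\in G$ is produced by a program of size $n$. Suppose that $d(o,\tau)\le R$ and $d(go,\tau\cdot w)\le R$. Then some word with the same trace as $w$ has a program of size polynomial in $n$.
\end{theorem}

\section{The algorithm}
\label{Sec:Alg}

Pairs of tracks at bounded distance fall into finitely many $G$-orbits. Since the action is free, a path with bounded steps is determined by its first point and the word recording the orbit of each step. A \emph{compressed path} is a program for this word. Only boundedly many constants occur below, so all information about pairs of nearby tracks can be kept in a finite table.

\begin{proposition}
\label{Straighten}
Fix $K$. Given a compressed $K$-monotone path from $\tau$ to $\tau'$, we can decide in polynomial time whether $\tau$ splits to $\tau'$. If it does, we can find a program for a word $w$ with $\tau\cdot w=\tau'$.
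\end{proposition}

\begin{proof}
Let $C$ be the bound given by Corollary~\ref{Fellow}. Build a transducer whose states are the orbits of pairs $(x,\sigma)$ with $d(x,\sigma)\le C$. On reading the step $(x,x')$ it may write any $v\in\Sigma^*$ with $|v|\le C$ and move to $(x',\sigma\cdot v)$, provided this is a state. It starts at $(\tau,\tau)$ and accepts at diagonal pairs. An accepting run writes a word $w$ with $\tau\cdot w=\tau'$. If $\tau$ splits to $\tau'$ then Corollary~\ref{Fellow} gives an accepting run. Apply Lemma~\ref{Transduce}.
\end{proof}

A \emph{route} from $x$ to $y$ consists of a track $\tau$ within $R$ of $x$ and a word $w$ with $\tau\cdot w$ within $R$ of $y$. We store the orbits of $(x,\tau)$ and $(\tau\cdot w,y)$ together with a program for $w$. These data are unchanged by translation.

A transducer turns a route into a compressed monotone path. Conversely, a compressed monotone path from $x$ to $y$ can be turned into a route in polynomial time. To do this, add a step of length at most $R$ at each end, in all possible ways, and apply Proposition~\ref{Straighten}. By Corollary~\ref{Dense} some attempt succeeds. In particular, routes can be reversed. The next result plays the role of free reduction.

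\begin{proposition}
\label{Multiply}
Given routes from $x$ to $y$ and from $y$ to $z$, we can compute a route from $x$ to $z$ in polynomial time.
\end{proposition}

\begin{proof}
Reverse the first route. We now have a route from $y$ to $x$, with first track $\tau$ and heap $P$, and a route from $y$ to $z$, with first track $\sigma$ and heap $P'$. Let $m$ be a median of $x,y,z$. We must locate $m$ in both heaps.

Given an ideal $I\subset P$ and a constant $K$, we can decide whether $\tau_I$ is within $K$ of some $\sigma_J$, and find $J$ if so. Namely, for each of the $O(1)$ tracks $\rho$ within $K$ of $\tau_I$, apply Proposition~\ref{Straighten} to the monotone path $\sigma,\tau,\dots,\tau_I,\rho$. If $\sigma$ splits to $\rho$, use Lemma~\ref{Traces} to ask whether the resulting trace is a prefix of that of $P'$. This test is correct by Lemma~\ref{Unique}.

By Theorem~\ref{Structure}(c) there is an ideal $H\subset P$ with $\tau_H$ near $m$. If $I\subset H$ then $\tau_I$ is between $y$ and $m$, hence between $y$ and $z$. So, by Theorem~\ref{Structure}(c) again, we may fix $K$ so that every $I\subset H$ passes the test. Conversely, if $I$ passes then $\tau_I$ is between $y$ and $x$ and also between $y$ and $z$. Thus for every $Y$,
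\[
d_Y(y,\tau_I)\lesssim\tfrac12\bigl(d_Y(y,x)+d_Y(y,z)-d_Y(x,z)\bigr)\approx d_Y(y,m).
\]
Corollary~\ref{Compare} then gives $|I\setminus H|=O(1)$.

Let $e_1<\dots<e_k$ be one of the $c$ chains of $P$, and put $\down e_0=\emptyset$. Binary search finds an index $j$ so that $\down e_j$ passes, and either $j=k$ or $\down e_{j+1}$ fails. This does not require the test to be monotone in $j$. If $j<k$ then $e_{j+1}\notin H$. So $\down e_j$ contains all elements of $H$ in this chain. Let $I$ be the union of the $c$ ideals found in this way. Then $H\subset I$ and $|I\setminus H|=O(1)$, so $\tau_I$ is near $m$. One more test, with a larger constant, finds $J$ with $\sigma_J$ near $\tau_I$.

Now travel from $x$ backwards along $P\setminus I$ to $\tau_I$, step to $\sigma_J$, and travel along $P'\setminus J$ to $z$. Both halves are monotone and they meet between $x$ and $z$. By the triangle inequality the whole path is monotone. Lemma~\ref{Traces}(a) gives a program for it, which we turn into a route.
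\end{proof}

Each use of Proposition~\ref{Multiply} may enlarge the programs polynomially, so we cannot simply iterate it. Theorem~\ref{Compress} lets us undo the growth.

\begin{theorem}
\label{Route}
Given a program for $g\in G$, we can compute a route from $o$ to $go$ in polynomial time.
\end{theorem}

\begin{proof}
Let $n$ be the size of the program, and let $g_A$ be the value of the non-terminal $A$. We compute routes from $o$ to $g_Ao$, working upwards. For generators use a table. If $A\to A'A''$, apply Proposition~\ref{Multiply} to $o$, $g_{A'}o$, and $g_Ao$. Replace the resulting word $w$ by $\nf(w)$ and apply Lemma~\ref{Recompress}.

By Theorem~\ref{Compress} and Lemma~\ref{Traces}(c), the word $\nf(w)$ has some program of size polynomial in $n$. So the program we keep has size bounded by a fixed polynomial in $n$, regardless of the earlier stages. Thus each of the $n$ stages takes polynomial time.
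\end{proof}

In the next statement $S$ may have boundary, which is fixed pointwise.

\begin{theorem}
\label{Main}
For every orientable surface $S$ of finite type, the compressed word problem for $\MCG(S)$ can be solved in deterministic polynomial time.
\end{theorem}

\begin{proof}
Suppose first that $S$ is as in Section~\ref{Sec:Tracks}. Compute a route from $o$ to $go$. If its word is longer than a certain constant then $g\ne1$, by (B7). Otherwise a table tells us whether $go=o$, that is, whether $g=1$.

Having a polynomial-time compressed word problem passes to finitely generated subgroups, direct products, and finite extensions~\cite{LS,Loh14}. So we may assume that $S$ is connected. If $S$ has boundary, attach a one-holed surface of genus two to each boundary component. This embeds $\MCG(S)$ in a group already treated~\cite[Theorem~3.18]{FM}. The remaining groups are virtually free, and are covered by~\cite{Loh06}.
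\end{proof}

\begin{remark}
If $\MCG(S)$ contains a free group of rank two then the problem is P-complete, by~\cite{Loh06}. By (B7), Theorem~\ref{Route} also gives a compressed quasi-geodesic for $g$, and so estimates its word length to within a constant factor. The tables and the degree of the polynomial depend on $S$; we claim no uniformity in the surface.
\end{remark}

\section{Braids, extensions, and Nielsen--Thurston type}
\label{Sec:Apps}

Taking $S$ to be a punctured disk gives:

\begin{corollary}
For each $m$, the compressed word problem for the braid group $B_m$ is in deterministic polynomial time. \qed
\end{corollary}

The arguments of~\cite[Sections~4 and~5]{Sch08}, in the general form given in~\cite{LS}, now apply one level higher.

\begin{corollary}
Let $H$ be a finitely generated subgroup of a mapping class group. Every finitely generated subgroup of $\Aut(H)$, and every mapping torus $H\rtimes\mathbb{Z}$, has polynomial-time word problem. \qed
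\end{corollary}

\begin{corollary}
Let $\pi$ be the fundamental group of a closed orientable surface of genus at least two, and let $1\to\pi\to E\to Q\to1$ be exact. If $Q$ is finitely generated with polynomial-time compressed word problem, then the same holds for $E$.
\end{corollary}

\begin{proof}
As $\pi$ has trivial center, $E$ embeds in $\Aut(\pi)\times Q$. The mapping class group of the once-punctured surface has index two in $\Aut(\pi)$~\cite[Chapter~8]{FM}.
\end{proof}

This covers, for example, surface bundles over surfaces with hyperbolic fiber. For uncompressed words the next result is due to Bell and Webb~\cite{BW}.

\begin{theorem}
Given a program for $g\in G$, we can decide in polynomial time whether $g$ is periodic, reducible of infinite order, or pseudo-Anosov.
\end{theorem}

\begin{proof}
Periodic elements have bounded order, so Theorem~\ref{Main} detects them. Suppose that $g$ has infinite order. Let $n$ be the size of the program and put $\ell=2^n$. Take a route from $o$ to $g^No$. Let $\Lambda$ be the greatest length of a stretch of its splitting sequence along which a single curve stays short, with the constant of Lemma~\ref{Short}.

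Suppose $g$ is reducible. For some $k$ depending only on $S$, the power $g^k$ is a multitwist or has a pseudo-Anosov component. So it translates the curve graph of a proper domain $Y$ by a definite amount. If $k$ divides $N$ then Lemma~\ref{Short}, applied to $Y$, gives $\Lambda\ge\varepsilon N-O(1)$ for a constant $\varepsilon>0$.

Suppose $g$ is pseudo-Anosov, and a curve $\alpha$ is short at two tracks $x,y$ of the sequence. If $\alpha$ cuts $Z$ then $d_Z(x,y)=O(1)$. By (B1) the orbit of $g$ in $\CC(S)$ is a quasi-geodesic with constants $O(\ell)$, so its Morse constant is $\ell^{O(1)}$. Hence there are $0\le i\le j\le N$, with $j-i\le\ell^{O(1)}$, so that the geodesic $[o,g^io]$ stays far from $\alpha$ unless $i=0$, and $[g^jo,g^No]$ does so unless $j=N$. If $\alpha$ does not cut $Z$ then (B3) gives
\[
d_Z(x,y)\lesssim d_Z(o,g^No)\lesssim d_Z(g^io,g^jo).
\]
By (B2) and (B7), $\Lambda\le\ell^{O(1)}$, independently of $N$.

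So $\Lambda$ separates the two cases when $N=k\ell^C$, for a large constant $C$. Then $g^N$ has a program of size $O(n)$, and we can compute the route. Pairs consisting of a track and a short curve form finitely many orbits. So a finite automaton can guess a stretch and follow a short curve along it. Give weight one to the moves in the stretch. Then $\Lambda$ is the maximal weight of a run, which we compute by multiplying max-plus matrices along the program.
\end{proof}

\begin{remark}
We do not settle the compressed conjugacy problem for $\MCG(S)$, nor the compressed word problem for $\Aut(F_m)$ with $m\ge3$.
\end{remark}

\section{Zippers}
\label{Sec:Zippers}

In this section we prove Theorem~\ref{Structure}.

Suppose the letter $a$ splits a branch $b$ of $\tau$, with ends $i$ and $j$. Collapse $\tau\cdot a$ onto $\tau$ by laying the new diagonal branch over $b$. This sends the new switch $i$ to the old switch $j$, and conversely: each cusp has travelled the length of $b$. Composing collapses gives, for any word $u$, a map $\kappa\colon\tau\cdot u\to\tau$ taking train paths to train paths.

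The \emph{zipper} $z_i$ is the path in $\tau$ swept out by the cusp $i$. It is initially trivial. Whenever a branch $b$ with end $i$ is split, $z_i$ is extended by $\kappa(b)$, oriented away from $i$. For a set $D$ of labels let $\tau[D]$ be the subgraph of $\tau$ spanned by the switches in $D$. Each of the following is checked for a single split, and then holds by induction on $|u|$.

\begin{enumerate}
\item[(Z1)] If all labels of $u$ lie in $D$ then the splits can be performed inside a regular neighborhood of $\tau[D]$, and $\kappa$ maps $(\tau\cdot u)[D]$ into $\tau[D]$. In particular the non-trivial zippers lie in $\tau[D]$.
\item[(Z2)] If a bi-infinite train path of $\tau\cdot u$ enters the switch $i$ from the small side, then its image arrives at $\kappa(i)$ along $z_i$. So zippers are train paths. Moreover, if a curve $\gamma$ carried by $\tau\cdot u$ runs over each branch at the time that branch is split, then every non-trivial zipper is a subpath of the periodic train path of $\gamma$.
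\item[(Z3)] The map $\kappa$ sends the boundary of a complementary region of $\tau\cdot u$ to the boundary of the corresponding region of $\tau$, with a detour along $z_i$ and back inserted at each cusp $i$.
\end{enumerate}

A vertex cycle runs over each branch at most twice. So (Z3) implies:
\begin{equation}
\label{Pieces}
\parbox{0.85\textwidth}{The image in $\tau$ of a vertex cycle of $\tau\cdot u$ is a concatenation of $O(1)$ branches and $O(1)$ subpaths of zippers.}
\end{equation}

Work in the hyperbolic metric attached to $\tau$. Write $\ell(\alpha)$ for the length of a closed geodesic; this is bounded below. Fix a lift $\tilde\alpha$. The \emph{winding} of a path about $\alpha$ is the supremum, over its lifts, of the diameter of the nearest point projection to $\tilde\alpha$, divided by $\ell(\alpha)$.

\begin{lemma}
\label{Wind}
Let $Y$ be an annulus with core $\alpha$. If all zippers have winding at most $m$ about $\alpha$ then $d_Y(\tau,\tau\cdot u)=O(m+1)$.
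\end{lemma}

\begin{proof}
For a curve $\beta$ crossing $\alpha$, choose a geodesic lift $\tilde\beta$ crossing $\tilde\alpha$, and let $t(\beta)$ be the length of its projection to $\tilde\alpha$. Counting the translates of one lift that cross another gives
\[
d_Y(\beta,\beta_0)\lesssim\bigl(t(\beta)+t(\beta_0)\bigr)/\ell(\alpha).
\]
The lines $\tilde\alpha$ and $\tilde\beta$ are very close along a stretch of length $t(\beta)-O(1)$. It follows that $t(\beta)\lesssim\ell(\alpha)+\ell(\beta)$. For otherwise the commutator of the two deck transformations would move a point of $\tilde\alpha$ by less than the injectivity radius, which is bounded below along simple closed geodesics.

Let $\beta_0$ and $\beta$ be vertex cycles of $\tau$ and of $\tau\cdot u$ that cross $\alpha$. As $\beta_0$ is short, $t(\beta_0)=O(\ell(\alpha))$. Likewise, either $t(\beta)=O(\ell(\alpha))$ or $t(\beta)\le2\ell(\beta)$. In the second case the stretch lies within $O(1)$ of boundedly many periods of the lifted train path of $\beta$. Then~\eqref{Pieces} gives $t(\beta)=O(m\ell(\alpha)+1)$.
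\end{proof}

\begin{lemma}
\label{Support}
Suppose all labels of $u$ lie in $D$, and $d_Y(\tau,\tau\cdot u)$ is large.
\begin{enumerate}
\item[(i)] If $Y$ is not an annulus then no curve disjoint from $\tau[D]$ cuts $Y$.
\item[(ii)] If $Y$ is an annulus then $\tau[D]$ contains a closed train path homotopic to a power of its core.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are finitely many orbits of pairs $(\tau,D)$. So the complement of a regular neighborhood of $\tau[D]$ is filled by curves, including its essential boundary curves, that cross $\tau$ boundedly often. If any curve in this complement cuts $Y$ then one of these does. By (Z1) that curve is short at both $\tau$ and $\tau\cdot u$. This bounds $d_Y(\tau,\tau\cdot u)$.

(ii) Let $\alpha$ be the core. By Lemma~\ref{Wind} some zipper has large winding. Being a uniform quasi-geodesic, one of its lifts stays within $O(1)$ of $\tilde\alpha$ for a large number of periods. A ball of bounded radius meets boundedly many lifted branches. So this lift traverses two oriented branches that differ by a non-trivial deck transformation preserving $\tilde\alpha$. The subpath between them closes up in $\tau[D]$.
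\end{proof}

\begin{proof}[Proof of Theorem~\ref{Structure}(a)]
Let $\sigma=\tau_{I\cap J}$. Let $u$ and $v$ be the words spelled by $I\setminus J$ and $J\setminus I$. Their sets of labels, $D$ and $D'$, are disjoint. Consider the square with corners $\sigma$, $\sigma\cdot u$, $\sigma\cdot v$, and $\sigma\cdot uv$. By (B7) it suffices to show that $d_Y$ is bounded on both $u$-sides or on both $v$-sides.

Suppose that $d_Y$ is large on one side of each kind. By (Z1) we have $(\sigma\cdot v)[D]=\sigma[D]$ and $(\sigma\cdot u)[D']=\sigma[D']$. So the conclusion of Lemma~\ref{Support} holds for both of the disjoint graphs $\sigma[D]$ and $\sigma[D']$. If $Y$ is an annulus we obtain disjoint lifted train paths with the same endpoints, which is impossible. Otherwise let $U$ be a regular neighborhood of $\sigma[D]$. No curve outside $U$, and no component of $\partial U$, cuts $Y$. So any curve of $\CC(Y)$ can be isotoped into $U$. It then cuts $Y$ and is disjoint from $\sigma[D']$, a contradiction.
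\end{proof}

\begin{proof}[Proof of Theorem~\ref{Structure}(b)]
If $L_Z$ is bounded take $I=P$. Otherwise, by Lemma~\ref{Short}, there is an ideal $I_0$ with $f_Z(I_0)=O(1)$ and with $\partial Z$ short at $\tau_{I_0}$. Replacing $\tau$ by $\tau_{I_0}$, we may assume that $\partial Z$ is short at $\tau$. If $L_Y$ is now bounded take $I=\emptyset$. Otherwise choose $J$ so that $d_Y(\tau_J,\tau')$ is bounded, but large enough for (B8). Let $\gamma$ be the resulting curve in $Y$. It is carried by $\tau_J$, and so by all earlier tracks.

Starting from $\tau$, perform available splits of $J$ at branches traversed by $\gamma$, for as long as possible. This gives an ideal $I\subset J$.

We claim that no split of $J\setminus I$ involves a switch that lies on $\gamma$ in $\tau_I$. A train path through a switch traverses its large half-branch. So a split at a branch missed by $\gamma$ involves two switches off $\gamma$, and does not change the set of switches on $\gamma$. The first split of $J\setminus I$ at a branch traversed by $\gamma$ would therefore commute with all earlier ones. It would be available at $\tau_I$, contrary to the choice of $I$. This proves the claim.

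Thus $\gamma$ is disjoint from $\tau_I[D]$, where $D$ is the set of labels of $J\setminus I$. Lemma~\ref{Support} now bounds $d_Y(\tau_I,\tau_J)$; when $Y$ is an annulus we again use that endpoints determine train paths. So $f_Y(I)\approx L_Y$.

It remains to bound $f_Z(I)$. By (Z2) the zippers for $I$ are subpaths of $\gamma$. Suppose $Z$ is an annulus with core $\alpha$. The geodesics $\gamma$ and $\alpha$ are distinct and disjoint. A lift of $\gamma$ is disjoint from $\tilde\alpha$ and from its own translates along $\tilde\alpha$, so $\gamma$ has winding at most one. Hence the zippers have bounded winding, and Lemma~\ref{Wind} applies.

Suppose $Z$ is not an annulus. Since $\partial Z$ is short at $\tau$, so is some curve $\delta\in\CC(Z)$. The geodesics $\delta$ and $\gamma$ are disjoint. By~\eqref{Pieces}, each vertex cycle of $\tau_I$ is homotopic to a concatenation of segments of the geodesic $\gamma$ and $O(1)$ geodesic arcs of bounded length. So it has bounded intersection with $\delta$. Thus $\pi_Z(\tau)$ and $\pi_Z(\tau_I)$ are both near $\delta$.
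\end{proof}

For $a\le L_Y$ define the ideal
\[
I(Y,a)=\bigcap\{I : f_Y(I)\ge a\}.
\]
These ideals increase with $a$, and are empty for $a\le0$. There is a constant $M$ so that
\begin{align}
f_Y(I(Y,a))&\approx a &&\text{if } 0\le a\le L_Y,\label{Level}\\
f_Z(I(Y,a))&\approx 0 &&\text{if } a\le L_Y-M \text{ and } Z\perp Y.\label{Perp}
\end{align}
The lower bound in~\eqref{Level} follows from (a) and~\eqref{Width}. For the upper bound, note that $I(Y,a)$ lies in the first prefix of $w$ with $f_Y\ge a$. For~\eqref{Perp}, note that $I(Y,a)$ lies in the ideal given by (b).

\begin{proof}[Proof of Theorem~\ref{Structure}(c)]
Let $x$ be between $\tau$ and $\tau'$, and put $x_Y=d_Y(\tau,x)$. For a large constant $C$ let $I_Y=I(Y,x_Y-C)$. We claim that $f_Z(I_Y)\lesssim x_Z$ for all $Y$ and $Z$. This is clear if $I_Y$ is empty, and follows from~\eqref{Perp} if $Z\perp Y$. Otherwise $x_Y-f_Y(I_Y)$ is large by~\eqref{Level}, and Lemma~\ref{Cross} gives the claim. Also $f_Z(I_Z)\approx x_Z$. So by (a) and~\eqref{Width}, the ideal $I=\bigcup_YI_Y$ has $f_Z(I)\approx x_Z$ for all $Z$. Now apply~\eqref{Coord}.
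\end{proof}

\section{Compressing a splitting sequence}
\label{Sec:Compress}

It remains to prove Theorem~\ref{Compress}. The idea is that each long segment of a geodesic in $\CC(Y)$ is a copy of a segment near one of $O(n)$ special places determined by the program. This limits the number of traces needed at each scale. Short segments are handled by induction on the domain.

\subsection*{Assemblies}

An \emph{assembly} in a heap $P$ is a list $Q_1,\dots,Q_m$ of convex sets in which each term is a singleton, or has the same trace as an earlier term, or is contained in the union of the earlier terms. The \emph{cost} of $U\subset P$ is the least length of an assembly whose union contains $U$. Cost is subadditive, since assemblies can be concatenated.

Given $m$ convex sets, consider the $2m$ ideals defining them. Partition $P$ into \emph{atoms} according to membership in these ideals. Each chain meets at most $2m+1$ atoms, so there are $O(m)$ atoms. List them in decreasing order of the number of ideals containing them. Then each initial union is an ideal. So atoms are convex, and the trace of each of the given sets is the product of the traces of its atoms.

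\begin{lemma}
\label{Assemble}
The trace of any term of an assembly of length $m$ is represented by a program of size polynomial in $m$.
\end{lemma}

\begin{proof}
We build a composition system producing a word $u_k$ for the trace of each $Q_k$, together with the projections of $u_k$ to all subalphabets of $\Sigma$. Singletons and repeated traces are immediate. In the remaining case $Q_k$ is a product of $O(m)$ atoms, each a convex subset of an earlier $Q_j$. By~\eqref{Cut}, each atom is represented by a concatenation of $O(1)$ truncations of projections of $u_j$. The same then holds for its projections. The system has size $O(m^2)$, and we convert it into a program.
\end{proof}

\subsection*{Moving a segment}

\begin{lemma}
\label{Window}
Let $\Gamma$ be a geodesic from $\pi_Y(\tau)$ to $\pi_Y(\tau')$. Suppose $x$ is between $y$ and $z$, and $\pi_Y(x)$ is within $O(1)$ of $\Gamma$. Suppose the nearest points on $\Gamma$ to $\pi_Y(y),\pi_Y(x),\pi_Y(z)$ occur in this order, with large gaps. Then $d_Z(\tau,x)+d_Z(x,\tau')\approx d_Z(\tau,\tau')$ for all $Z\sqsubseteq Y$.
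\end{lemma}

\begin{proof}
We may assume that $Z\neq Y$ and that both $d_Z(\tau,x)$ and $d_Z(x,\tau')$ are large. By (B3), $\partial Z$ is near $x$ in $\CC(Y)$. The geodesics $[\tau,y]$ and $[z,\tau']$ stay far from this point. So $d_Z(\tau,y)$ and $d_Z(z,\tau')$ are bounded, and we use that $x$ is between $y$ and $z$.
\end{proof}

\begin{lemma}
\label{Adjust}
Suppose $\partial Y$ is short at both $x$ and $y$. Then there is $\psi\in G$ with $d_Z(\psi x,y)=O(1)$ for all $Z\perp Y$, which preserves every $Z\sqsubseteq Y$ and moves the points of its curve graph by $O(1)$.
\end{lemma}

\begin{proof}
If $Y=S$ take $\psi=1$. There are finitely many orbits of pairs consisting of a domain and a track at which its boundary is short. So there is $h\in G$, preserving each component of $\partial Y$ and its sides, with $d(hx,y)=O(1)$. Write $h=\chi\psi$, with $\chi$ supported in $Y$ and $\psi$ supported in the complement.

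A mapping class supported in a subsurface moves the curve graph of a disjoint domain by $O(1)$, except that it may coarsely translate the curve graph of a boundary annulus. We may transfer twists about $\partial Y$ between $\chi$ and $\psi$. If $Y$ is not an annulus, do this so that $\chi$ moves the curve graphs of the boundary annuli by $O(1)$. If $Y$ is an annulus, do it so that $\psi$ moves $\CC(Y)$ by $O(1)$. Then $\psi=\chi^{-1}h$ is as required.
\end{proof}

\subsection*{Blocks}

Now take $g,n,\tau,w$ as in Theorem~\ref{Compress}. Let $\tau'=\tau\cdot w$ and let $P$ be the heap of $w$. Note that $L_Y=O(2^n)$. Enlarge $M$ so that it exceeds the constant in (B3), and so that $\partial Y$ is short at $\tau_{I(Y,a)}$ whenever $M\le a\le L_Y-M$. This is possible by Lemma~\ref{Short}.

For integers $M\le a\le a'\le L_Y-M$, the \emph{$Y$-block} over $[a,a']$ is the convex set $I(Y,a')\setminus I(Y,a)$. Its \emph{length} is $a'-a$. The block over $[a,a+s]$ is \emph{padded} if $[a-3s,a+4s]\subset[0,L_Y]$.

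\begin{lemma}
\label{Blocks}
There is a constant $C_0$ so that, for each power of two $s\ge C_0n$, there is a set $\F_s$ of $O(n)$ traces with the following property. Every padded $Y$-block of length $s$ is covered by $O(1)$ singletons and $O(1)$ convex sets $Q$. Each $Q$ has its trace in $\F_s$ and lies, apart from $O(1)$ elements, in a padded $Y$-block of length $s/2$.
\end{lemma}

\begin{proof}
For each production $A\to A'A''$ fix a median $m_A$ of $o$, $g_{A'}o$, and $g_Ao$. Using Corollary~\ref{Dense}, also fix a splitting sequence from near $o$ to near $g_Ao$. Let $q(A,X,t)$ be the track given by the ideal $I(X,t)$ of this sequence. Call a pair $(A,X)$ \emph{special} if the boundary of the domain $X$ is short at $m_A$; this includes $X=S$. There are $O(n)$ special pairs.

Consider a padded $Y$-block over $[a,a+s]$. Parametrize a geodesic $\Gamma$ from $\pi_Y(\tau)$ to $\pi_Y(\tau')$ by $[0,L_Y]$. Let $p(x)$ be the parameter of a vertex of $\Gamma$ nearest to $\pi_Y(x)$.

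\emph{Step 1: find a special pair.} A node of the production tree, labelled $A$ and preceded by a prefix with value $h$, has \emph{ends} $ho$ and $hg_Ao$. If $A\to A'A''$ then its \emph{middle} is $hg_{A'}o$. Its \emph{span} is the interval between the $p$-values of its ends. Fix a large constant $C_1$ and put
\[
W_k=[a-3s+kC_1,\ a+4s-kC_1].
\]
The span of the root contains $W_1$. If the span of an internal node contains $W_k$, then either its middle has $p$-value in $W_{k+1}$, or the span of one of its children contains $W_{k+1}$. The tree has height at most $n$ and the spans of generators are bounded. So, taking $C_0$ much larger than $C_1$, we reach a node with the following properties. Its span contains $[a-2s,a+3s]$. The $p$-value of its middle lies in $W_0$, inside the span, and at least $C_1$ from both ends of the span.

Let $A$ and $h$ belong to this node, and put $X=h^{-1}Y$. By hyperbolicity, a geodesic in $\CC(Y)$ between the ends of the node follows $\Gamma$ along the span, and $\pi_Y(hm_A)$ is within $O(1)$ of $\Gamma(p(hg_{A'}o))$. By Lemma~\ref{Short}, $(A,X)$ is special.

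\emph{Step 2: choose reference points.} Consider the tracks $hq(A,X,t)$, where $t$ is a multiple of $s/4$. By~\eqref{Level}, their projections follow $\Gamma$ along $[a-s,a+2s]$ with spacing $s/4+O(1)$. Choose consecutive ones $x_0,\dots,x_r$, in order of increasing $p$, with
\[
p(x_0)\in[a-s/2,\,a-s/8],\qquad p(x_r)\in[a+9s/8,\,a+3s/2].
\]
Then $r=O(1)$. The values of $t$ used are within $O(s)$ of $d_X(o,m_A)$. So for fixed $s$, as $Y$ and $a$ vary, the pairs $(x_{j-1},x_j)$ lie in only $O(n)$ orbits.

Each $x_j$ is between the ends of the node, and far from both in $\CC(Y)$. So $\partial Y$ is short at $x_j$. By~\eqref{Perp}, applied to the sequence for $A$, we have $d_Z(x_j,x_0)=O(1)$ for all $Z\perp Y$.

\emph{Step 3: move them into $P$.} Apply Lemma~\ref{Adjust} to $x_0$ and $\rho=\tau_{I(Y,a)}$ to obtain $\psi$. We claim that each $\psi x_j$ is between $\tau$ and $\tau'$. For $Z\sqsubseteq Y$ the required inequality follows from Lemma~\ref{Window}. For every other $Z$ we have $d_Z(\psi x_j,\rho)=O(1)$. This holds for $Z\perp Y$ by Step~2 and the choice of $\psi$, and for $Z$ cut by $\partial Y$ because $\partial Y$ is short at both tracks. The claim follows.

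Theorem~\ref{Structure}(c) now gives ideals $J_j$ with $\tau_{J_j}$ near $\psi x_j$. They satisfy $f_Y(J_j)\approx p(x_j)$, and $f_Z(J_j)\approx0$ for $Z\perp Y$. Lemma~\ref{Cross} and Corollary~\ref{Compare} together imply:
\begin{equation}
\label{Nested}
\parbox{0.85\textwidth}{If $f_Z(I)\approx0$ for all $Z\perp Y$, and $f_Y(J)-f_Y(I)$ is large, then $|I\setminus J|=O(1)$.}
\end{equation}
So $I_j=J_0\cup\dots\cup J_j$ differs from $J_j$ in $O(1)$ elements. Put $Q_j=I_j\setminus I_{j-1}$. The pair $(\tau_{I_{j-1}},\tau_{I_j})$ is within $O(1)$ of $\psi(x_{j-1},x_j)$, so it lies in one of $O(n)$ orbits. By Lemma~\ref{Unique} its orbit determines the trace of $Q_j$. These traces form $\F_s$.

\emph{Step 4: check the covering.} Since $f_Y(I_r)\ge a+s$ we have $I(Y,a+s)\subset I_r$. By~\eqref{Nested}, $|I_0\setminus I(Y,a)|=O(1)$. So the $Q_j$ cover all but $O(1)$ elements of the block.

Finally, put $a'=p(x_{j-1})-s/8$. Since $f_Y(I_{j-1})\ge a'$ we have $I(Y,a')\subset I_{j-1}$. Since $f_Y(I_j)\approx a'+3s/8$, it follows from~\eqref{Nested} that $|I_j\setminus I(Y,a'+s/2)|=O(1)$. So all but $O(1)$ elements of $Q_j$ lie in the block over $[a',a'+s/2]$. That block is padded because $a-5s/8\le a'\le a+3s/2$.
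\end{proof}

Let $B_Y$ be the block over $[M,L_Y-M]$, or the empty set if $L_Y\le2M$. Put $U_Y=\bigcup_{Z\sqsubseteq Y}B_Z$.

\begin{lemma}
\label{Miss}
If $I\subset J$ and $J\setminus I$ is disjoint from $B_Z$ then $d_Z(\tau_I,\tau_J)=O(1)$.
\end{lemma}

\begin{proof}
Assume $L_Z>2M$ and put $a=\min\{f_Z(J),L_Z-M\}$. Then $I(Z,a)\subset J$, so the hypothesis gives $I(Z,a)\subset I\cup I(Z,M)$. By Theorem~\ref{Structure}(a) and~\eqref{Level}, $f_Z(J)\approx a\lesssim f_Z(I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Compress}]
Fix $Y$, and suppose that $b\ge1$ bounds the cost of $U_Z$ for all $Z\sqsubset Y$. We will show that $U_Y$ has cost $O(n^3b)$.

If $Y$ is not an annulus, a vertex $v$ of $\CC(Y)$ has at most three \emph{associated} domains: the annulus about $v$ and the components of $Y\setminus v$ other than pants. Every $Z\sqsubset Y$ not cut by $v$ is nested in, or equal to, one of these. If $Y$ is an annulus there are no domains $Z\sqsubset Y$, and we associate none.

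\emph{Short blocks.} Let $B=J'\setminus I'$ be a $Y$-block of length $O(n)$. A geodesic from $\pi_Y(\tau_{I'})$ to $\pi_Y(\tau_{J'})$ has $O(n)$ vertices. Take an assembly of length $O(nb)$ covering $U_X$ for every domain $X$ associated to one of them. This cuts $B$ into $O(nb)$ atoms. Write an uncovered atom as $J\setminus I$, with $I'\subset I\subset J\subset J'$.

We claim that $d_Z(\tau_I,\tau_J)=O(1)$ for all $Z\ne Y$. If $Z\sqsubseteq X$ for one of the associated domains, use Lemma~\ref{Miss}. In all other cases $d_Z(\tau_{I'},\tau_{J'})$ is already bounded: by (B3) if $Z\sqsubset Y$, by~\eqref{Perp} if $Z\perp Y$, and by (B6) if $\partial Y$ cuts $Z$. This proves the claim. As $d_Y(\tau_I,\tau_J)=O(n)$, the atom has $O(n)$ elements, by (B2) and (B7). Adding these as singletons shows that $B$ has cost $O(n^2b)$.

\emph{The block $B_Y$.} We may assume that $C_0\ge M$. Let $s_0$ be the least power of two with $s_0\ge C_0n$. Cover $B_Y$ by two blocks of length $O(n)$ at its ends, together with $O(1)$ padded blocks of each of the lengths $s_0,2s_0,4s_0,\dots$, growing towards the middle. There are $O(n)$ lengths. Call these padded blocks \emph{needed}.

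For each length $s>s_0$, consider the sets $Q$ that Lemma~\ref{Blocks} provides for all padded $Y$-blocks of length $s$. Choose one representative $Q$ for each trace that occurs. Declare the corresponding block of length $s/2$ to be needed as well. There are then $O(n)$ needed blocks of each length.

We cover the needed blocks in order of length. Those of length $s_0$ cost $O(n^3b)$ in total. Suppose those of length $s/2$ are covered. Each representative for length $s$ can then be added to the assembly, after $O(1)$ singletons. After that, any convex set with the same trace can be added. So each needed block of length $s$ is covered using $O(1)$ further terms. Thus $B_Y$ has cost $O(n^3b)$.

\emph{The rest of $U_Y$.} Suppose $Z\sqsubset Y$ and $B_Z$ is non-empty. Let $\Gamma$ be a geodesic from $\pi_Y(\tau)$ to $\pi_Y(\tau')$, fixed independently of $Z$. By (B3) some vertex $\Gamma(t)$ does not cut $Z$. Suppose that $t$ and $L_Y-t$ are both large compared with $M$. Since $\partial Z$ is short at $\tau_{I(Z,M)}$ we have $f_Y(I(Z,M))\approx t$, and so $I(Y,M)\subset I(Z,M)$. A geodesic in $\CC(Y)$ from $\tau_{I(Y,L_Y-M)}$ to $\tau'$ stays far from $\Gamma(t)$. So (B3) gives $f_Z(I(Y,L_Y-M))\ge L_Z-M$, and hence $I(Z,L_Z-M)\subset I(Y,L_Y-M)$. Therefore $B_Z\subset B_Y$.

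Every remaining $B_Z$ lies in $U_X$, for one of the $O(1)$ domains $X$ associated to vertices near the ends of $\Gamma$. So $U_Y$ has cost $O(n^3b)$, as promised.

\emph{Conclusion.} Chains of nested domains have bounded length. So by induction $U_S$ is covered by an assembly of polynomial length. By Lemma~\ref{Miss}, (B2), and (B7), each uncovered atom has $O(1)$ elements. Add these as singletons, and then add $P$ itself. Lemma~\ref{Assemble} gives the required program.
\end{proof}

\end{document}
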